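\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\title[The H\"older exponent in Hilbert's nineteenth problem]{The order of the H\"older exponent in \\ Hilbert's nineteenth problem in the plane}
\author{Claude}
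\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to absolute constants, the best H\"older exponent for the gradients of minimizers of uniformly elliptic variational integrals in the plane. If $\lambda I\le D^2F\le \Lambda I$, this exponent is comparable to $(\lambda/\Lambda)^{1/4}$, while linear equations and general Leray--Lions equations allow only the order $(\lambda/\Lambda)^{1/2}$. The proof is a length--area estimate for a quasiregular map of the hodograph plane. When $D^2F$ has no upper bound, the same estimate gives the sharp modulus of continuity $\log^{-2}(1/r)$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with minimizers of the planar variational integral
\begin{equation}\label{energy}
\int_\Omega F(\nabla u)\,dm(z), \qquad \Omega\subset\R^2=\C,
\end{equation}
that is, with weak solutions of the Euler--Lagrange equation
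\begin{equation}\label{EL}
\div \nabla F(\nabla u)=0 .
\end{equation}
To begin with, the integrand is uniformly elliptic: $F\in C^{1,1}$ and
\begin{equation}\label{ell}
\lambda I\le D^2F\le \Lambda I \quad\text{a.e.}, \qquad \kappa:=\Lambda/\lambda .
\end{equation}
Morrey \cite{Morrey} proved that minimizers have H\"older continuous gradients. This was the step which completed the solution of Hilbert's nineteenth problem in two dimensions, see the survey \cite{Mooney}. We study the quantitative form of the problem. Let $\beta(\kappa)$ be the supremum of those $\gamma\le 1$ for which all minimizers of all integrands satisfying \eqref{ell} lie in $C^{1,\gamma}_{\loc}$. How does $\beta(\kappa)$ depend on $\kappa$?

\smallskip

Regarding \eqref{EL} as a linear equation in non-divergence form leads to exponents of order $1/\kappa$, see \cite{BK}, \cite{HouZhu}. It is better to differentiate the equation. The theorem of Piccinini and Spagnolo \cite{PS}, which is sharp for linear equations in divergence form, then gives $\beta(\kappa)\ge \kappa^{-1/2}$. For the linear theory in higher dimensions we refer to \cite{Guerra}.

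Astala, Clop, Faraco, J\"a\"askel\"ainen and Koski \cite{ACFJK} discovered that the autonomous structure yields more. They showed that a strongly elliptic Leray--Lions equation $\div A(\nabla u)=0$ is equivalent to a nonlinear Beltrami equation
\begin{equation}\label{bel}
f_{\bar z}=\cH(f_z), \qquad f=u+iv,
\end{equation}
where $\cH$ is $\frac{K-1}{K+1}$-Lipschitz. For \eqref{EL} one has $K=\sqrt\kappa$. The directional derivatives of $f$ are quasiregular, and by running Morrey's argument with a weighted sum of their Jacobians they reached the exponent $\min\{\frac4{3K+1},\frac{K+1}{3K-1}\}$. Their conjecture that the best exponent for \eqref{bel} is $\frac{3}{2K+1}$ was recently proved by Huang and Zhu \cite{HuangZhu}. Thus the best bound available is
\begin{equation}\label{known}
\beta(\kappa)\ge \frac{3}{2\sqrt\kappa+1}.
\end{equation}
However, the extremal field $A$ of \cite{ACFJK} is not a gradient, so the variational case is left open. We know of no earlier example showing even that $\beta(\kappa)\to0$. Our main result gives the true order, which is the square root of the one in \eqref{known}. We write $\D_r$ for the disc of radius $r$ about the origin, and $\D=\D_1$.

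\begin{thm}\label{main}
Under the assumption \eqref{ell}, every minimizer $u\in W^{1,2}(\D)$ of \eqref{energy} satisfies
\begin{equation}\label{mainest}
[\nabla u]_{C^{\alpha_\kappa}(\D_{1/2})}\le C(\kappa)\,\|\nabla u\|_{L^2(\D)},
\qquad \alpha_\kappa=\tfrac1{20}\,\kappa^{-1/4}.
\end{equation}
The power of $\kappa$ cannot be improved. In fact, for every $\kappa\ge1$,
\begin{equation}\label{twosided}
\tfrac1{20}\,\kappa^{-1/4}\le \beta(\kappa)\le 2\,\kappa^{-1/4}.
\end{equation}
\end{thm}

The upper bound comes from an explicit integrand which is quadratic in each of eight sectors. We have not optimized the constants, and the lower bound overtakes \eqref{known} only from $\kappa= 30^4$ on.

\smallskip

We next remove the upper bound in \eqref{ell}. De Silva and Savin \cite{DS} asked whether Lipschitz minimizers are as regular as the Legendre transform $F^*$. If $D^2F\ge I$, then $F^*\in C^{1,1}$, and \cite[Theorem 1.2]{DS} shows that minimizers in the plane are $C^1$. Their $W^{2,2}$-bound and the Courant--Lebesgue lemma give the gradient the modulus of continuity $\log^{-1/2}(1/r)$. See \cite{LL} for $C^1$-regularity under weaker hypotheses. Our method finds the optimal modulus. Here $F$ need not be differentiable, and minimality is understood with respect to compactly supported Lipschitz variations.

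\begin{thm}\label{onesided}
Suppose that $F(p)-\frac12|p|^2$ is convex on $\C$ and that $F$ is $L$-Lipschitz on $\D_4$. If $u$ is a minimizer in $\D$ with $|\nabla u|\le1$, then
\begin{equation}\label{logest}
|\nabla u(z_1)-\nabla u(z_0)|\le \frac{C(L)}{\log^2\big(2/|z_1-z_0|\big)},\qquad z_0,z_1\in\D_{1/2}.
\end{equation}
\end{thm}

The normalizations can always be achieved by scaling. The next theorem shows that \eqref{logest} is sharp, and that on the H\"older scale the question of De Silva and Savin has a negative answer already in the plane.

\begin{thm}\label{sharp}
For each $0<r\le 1/e$ there are $F$ and $u$ as in Theorem \ref{onesided}, with $L=10$, and a point $z$ with $|z|=r$, such that
\[
|\nabla u(z)-\nabla u(0)|\ge e^{-2}\log^{-2}(1/r).
\]
Moreover, there is a single integrand $F$, with $F(p)-\frac12|p|^2$ convex, which for every $\gamma>0$ has a Lipschitz minimizer that is not in $C^{1,\gamma}_{\loc}$.
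\end{thm}

As in \cite{ACFJK}, a better exponent for the autonomous equation widens the range of the Schauder estimates.

\begin{cor}\label{schauder}
Let $0<\gamma<\alpha_\kappa$. Assume that $F(z,\cdot)$ satisfies \eqref{ell} for each $z\in\Omega$, and that
\[
|\nabla_pF(z_1,p)-\nabla_pF(z_0,p)|\le H\,|z_1-z_0|^\gamma(1+|p|).
\]
If $g\in C^\gamma(\Omega,\R^2)$, then every $W^{1,2}_{\loc}$-solution of $\div\nabla_pF(z,\nabla u)=\div g$ belongs to $C^{1,\gamma}_{\loc}(\Omega)$.
\end{cor}

As in \cite{ACFJK}, we compare lengths with areas for a quasiregular map, using a weight adapted to the problem. Our map is built from a solution of the hodograph equation. In terms of $f=u+iv$, it corresponds to the map $zf_z+\bar zf_{\bar z}-f$, which we regard as a function of $\nabla u$. In this variable the Hessian of $F$ can be integrated exactly along lines. One choice of the weight exploits the lower bound in \eqref{ell}, another exploits the upper bound, and the product of the resulting estimates contains $\kappa^{1/4}$.

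The hodograph transformation and the length--area method are classical, see for instance \cite{AIM}, \cite{IM}. The reduction to entire solutions in Proposition \ref{compare} was suggested by the maximum principle for divided differences which Katgi \cite{Katgi} established for the orthotropic $p$-Laplacian.

\smallskip

We close the introduction with what remains open. The exact value of $\beta(\kappa)$ is not determined here, and we do not know whether $\kappa^{1/4}\beta(\kappa)$ has a limit as $\kappa\to\infty$. By Theorem \ref{main} and Remark \ref{asymp}, its limit points lie between $1/20$ and $2^{3/4}/\pi$.

\section{Connection to the hodograph equation}

We write $p=p_1+ip_2$ for the gradient variable and $\xi^\perp=i\xi$. Numerical subscripts on $F$ and $h$ denote derivatives in $p$. Three standard facts will be used.

\begin{itemize}
\item[(Q1)] A non-constant quasiregular map is open and discrete, and its local degree is positive at every point. A $K$-quasiregular map of $\C$ has the form $Q\circ\phi$, where $Q$ is entire and $\phi:\C\to\C$ is $K$-quasiconformal \cite[Chapter 5]{AIM}.
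\item[(Q2)] If $\phi:\C\to\C$ is $K$-quasiconformal and $U=\phi^{-1}(\D_r)$, then $U$ contains a disc of radius $c(K)\diam U$. This is a consequence of quasisymmetry \cite[Chapter 3]{AIM}.
\item[(Q3)] Solutions of $\phi_{\bar p}=\nu_1\phi_p+\nu_2\overline{\phi_p}$, with smooth coefficients satisfying $|\nu_1|+|\nu_2|<1$, are smooth. If a solution is injective near a point, its Jacobian is positive at that point \cite{HW}, \cite{ACFJK17}.
\end{itemize}

The estimates will first be proved for smooth integrands which are quadratic near infinity, and the appendix removes this restriction. For $M\ge2$, let $\cF_M$ consist of all $F\in C^\infty(\C)$ such that
\begin{equation}\label{class}
D^2F\ge I,\qquad |\nabla F(p)|\le M(1+|p|),\qquad D^2F(p)=\Gamma I\ \text{ for }|p|\ge M,
\end{equation}
where $\Gamma\in[1,M]$ is a constant. In this section and the next, $C$ denotes constants that depend only on $M$. In particular, they do not depend on $\sup|D^2F|$.

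The hodograph equation associated with \eqref{EL} is the linear equation
\begin{equation}\label{hod}
F_{22}h_{11}-2F_{12}h_{12}+F_{11}h_{22}=0,
\end{equation}
or equivalently $\tr\big((D^2F)^{-1}D^2h\big)=0$. It has a two-dimensional family of entire solutions with injective gradients.

\begin{lem}\label{model}
Let $F\in\cF_M$. There are smooth solutions $h_c$, $c\in\C$, of \eqref{hod} whose gradients $Z_c=\nabla h_c$ depend $\R$-linearly on $c$, are diffeomorphisms of $\C$ for $c\neq0$, and satisfy
\begin{equation}\label{koebe}
|Z_c(p)-\overline{cp}|\le 5M|c|,\qquad p\in\C.
\end{equation}
\end{lem}

\begin{proof}
For $g=2h_p=\overline{\nabla h}$, equation \eqref{hod} reads
\begin{equation}\label{hodbel}
g_{\bar p}=\Re(\nu g_p),\qquad \nu=F_{\bar p\bar p}/F_{p\bar p}.
\end{equation}
The coefficient $\nu$ is smooth, it vanishes outside $\D_M$, and $\sup|\nu|<1$. Conversely, if $g$ solves \eqref{hodbel}, then $g_{\bar p}$ is real, so $\bar g$ is the gradient of a solution of \eqref{hod}.

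Let $\mathcal C$ and $\mathcal S$ be the Cauchy and Beurling transforms. Since $\mathcal S$ is an isometry of $L^2(\C)$, the equation $\sigma=\Re(\nu(c+\mathcal S\sigma))$ has a unique solution $\sigma\in L^2(\C)$. It is $\R$-linear in $c$ and vanishes outside $\D_M$. Then $g=cp+\mathcal C\sigma$ solves \eqref{hodbel}. It is quasiregular and equals $cp+O(1/p)$ at infinity. For $c\ne0$ it is therefore a homeomorphism by (Q1), and a diffeomorphism by (Q3).

For $|p|>M$ we have $g/c=p+\sum_{n\ge1}b_np^{-n}$, and the area theorem gives $|b_n|\le M^{n+1}$. Hence $|g-cp|\le M|c|$ for $|p|\ge 2M$. By the maximum principle, $|g|\le 3M|c|$ in $\D_{2M}$. Thus $Z_c=\bar g$ satisfies \eqref{koebe}.
\end{proof}

These special solutions control all the others.

\begin{prop}\label{compare}
Let $F\in\cF_M$, and let $u$ be a smooth solution of \eqref{EL} near $\overline\D$ with $|\nabla u|\le M$. Given $z_0,z_1\in\D_{1/2}$, put $P_j=\nabla u(z_j)$. Then there is $c$ with $|c|=1$ such that
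\[
|Z_c(P_1)-Z_c(P_0)|\le 48M\,|z_1-z_0|.
\]
\end{prop}

\begin{proof}
We may assume that $P_1\ne P_0$. By Lemma \ref{model}, the $\R$-linear map $c\mapsto Z_c(P_1)-Z_c(P_0)$ is injective, hence onto. Choose $c$ with
\[
Z_c(P_1)-Z_c(P_0)=z_1-z_0 .
\]
It suffices to show that $|c|>1/(48M)$, since we can then divide by $|c|$.

The map $\Psi(z)=z-Z_c(\nabla u(z))$ takes the same value at $z_0$ and $z_1$. We claim that it is quasiregular. With $A=D^2F(\nabla u)$, the symmetric matrices
\[
X=A^{-1/2}\,D^2h_c(\nabla u)\,A^{-1/2},\qquad Y=A^{1/2}\,D^2u\,A^{1/2}
\]
have trace zero, by \eqref{hod} and \eqref{EL}. So both act as complex antilinear maps, and $I-XY$ is complex linear. As $D\Psi=A^{1/2}(I-XY)A^{-1/2}$, the claim follows.

Suppose that $|c|\le 1/(48M)$. Then $|\Psi(z)-z|\le 1/8$ on $\overline\D$ by \eqref{koebe}. Hence $|\Psi(z_0)|<5/8$, and $\Psi$ has degree one in $\D$ with respect to the value $\Psi(z_0)$. By (Q1) this value is taken only once, a contradiction.
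\end{proof}

It remains to bound $|Z_c(P)-Z_c(P_0)|$ from below. Fix $|c|=1$ and $|P_0|\le M$, and subtract from $h_c$ its tangent plane at $P_0$. The result is a solution $h$ of \eqref{hod} with
\[
h(P_0)=0,\qquad \nabla h=Z:=Z_c-Z_c(P_0).
\]
The left hand side of \eqref{hod} is the curl of $D^2F\,(\nabla h)^\perp$. Therefore there is a function $h^*$ with $h^*(P_0)=0$ and
\begin{equation}\label{conj}
\nabla h^*=D^2F\,(\nabla h)^\perp .
\end{equation}
We set
\[
w=h+ih^*,\qquad U_t=\{p:|w(p)|<t\}.
\]
For orientation, $Z^{-1}$ is the gradient of an entire solution of \eqref{EL}. If $f$ is the associated solution of \eqref{bel}, then $\bar w\circ Z^{-1}$ is $zf_z+\bar zf_{\bar z}-f$, up to normalization. We shall use only the following properties.

\begin{lem}\label{wlemma}
In this situation the following hold.
\begin{enumerate}
\item $|w(P)|\le C|Z(P)|$ whenever $|P|\le M$.
\item $U_1\subset\D_C$.
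\item $w=\phi^2$, where $\phi:\C\to\C$ is quasiconformal and $\phi(P_0)=0$. The distortion of $\phi$ is bounded in terms of $\sup|D^2F|$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $|P|\le M$ and $z=Z(P)$. The smooth path $\gamma(\tau)=Z^{-1}(\tau z)$, $0\le\tau\le1$, joins $P_0$ to $P$, and by \eqref{koebe} it stays in $\D_C$. We have $dh=Z\cdot dp$ and $dh^*=Z^\perp\cdot d(\nabla F)$. Integration by parts along $\gamma$ gives
\[
h(P)=\int_0^1 z\cdot\big(P-\gamma(\tau)\big)\,d\tau,\qquad
h^*(P)=\int_0^1 z^\perp\cdot\big(\nabla F(P)-\nabla F(\gamma(\tau))\big)\,d\tau,
\]
and (1) follows from \eqref{class}.

For $|p|>M$ the function $W=h+ih^*/\Gamma$ is holomorphic, and $W'=\bar Z$ satisfies $|W'-cp|\le C$. By (1), $|W|\le|w|\le C$ on $\partial\D_M$. Integrating along rays we obtain
\[
|W(p)-\tfrac12cp^2|\le C|p|,\qquad |p|\ge M .
\]
Since $|w|\ge|W|$, this proves (2). It also shows that $w$ is a proper map of degree two.

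By \eqref{conj}, the Jacobian of $w$ is
\begin{equation}\label{jac}
J_w=D^2F\,(\nabla h)^\perp\cdot(\nabla h)^\perp .
\end{equation}
Thus $|Dw|^2\le(1+\sup|D^2F|^2)J_w$, and $w$ is quasiregular. By (Q1), $w=Q\circ\phi$, where we may take $\phi(P_0)=0$, and $Q$ is a quadratic polynomial. The system \eqref{conj} is a linear Beltrami equation of the kind in (Q3), see \cite[Section 16.1]{AIM} or \cite[Section 2]{ACFJK}. As $w$ and $Dw$ vanish at $P_0$, the map $w$ is not injective near $P_0$, and $Q$ has a double zero at the origin. Multiplying $\phi$ by a constant gives (3).
\end{proof}

In particular, each $U_t$ is a bounded domain containing $P_0$, and $w$ takes every value at most twice.

\section{Length and area}

The next lemma is the core of the paper. It needs only a lower bound for the Hessian. In place of an upper bound it uses the integral of $F_{ee}=D^2F\,e\cdot e$ over a segment parallel to $e$, which is simply an increment of $\nabla F\cdot e$.

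\begin{lem}\label{la}
Let $F\in C^\infty(\C)$ with $D^2F>0$, and let $w=h+ih^*$ be a smooth map which satisfies \eqref{conj} and takes every value at most twice. Let $0<s<t$, and suppose that $U_s$ and $U_t$ are bounded domains, with $D^2F\ge\lambda I$ in $U_t$. Let $e$ be a unit vector, and let $a,b>0$ be such that
\begin{equation}\label{ab}
|\Sigma|\le a,\qquad \int_\Sigma F_{ee}\le b
\end{equation}
for all segments $\Sigma\subset U_t$ parallel to $e$. Then, with $\mu=\sqrt{\lambda b/a}$,
\begin{equation}\label{laest}
\Big(\log\frac ts-|\log\mu|\Big)\,\osc_{U_s}(p\cdot e^\perp)\le 2\pi\sqrt{ab/\lambda}.
\end{equation}
\end{lem}

\begin{proof}
We may assume that $\ell:=\log(t/s)-|\log\mu|>0$. By \eqref{conj} and \eqref{jac}, at each point of $U_t$ we have
\begin{equation}\label{cs}
|\partial_eh|^2\le \frac{J_w}{\lambda},\qquad
|\partial_eh^*|^2=\big(D^2F\,(\nabla h)^\perp\cdot e\big)^2\le F_{ee}\,J_w .
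\end{equation}
The second estimate is the Cauchy--Schwarz inequality for the form $D^2F$. Consider the weighted map $W=h+ih^*/\mu$. Its Jacobian is $J_W=J_w/\mu$, so
\begin{equation}\label{point}
|\partial_eW|^2\le\Big(\frac\mu\lambda+\frac{F_{ee}}\mu\Big)J_W\qquad\text{in }U_t .
\end{equation}

Put $s_1=s\max\{1,1/\mu\}$ and $t_1=t\min\{1,1/\mu\}$, so that $\log(t_1/s_1)=\ell$. Then $|W|<s_1$ in $U_s$ and $|W|\ge t_1$ on $\partial U_t$. Let $E=\{s_1<|W|<t_1\}$. Since $W$ takes every value at most twice, the area formula gives
\begin{equation}\label{area}
\int_E\frac{J_W}{|W|^2}\,dm\le 2\int_{s_1<|\zeta|<t_1}\frac{dm(\zeta)}{|\zeta|^2}=4\pi\ell .
\end{equation}

Take a line parallel to $e$ that meets $U_s$, and let $\Sigma$ be a component of its intersection with $U_t$ that meets $U_s$. Both endpoints of $\Sigma$ lie on $\partial U_t$. Hence $|W|$ crosses the interval $(s_1,t_1)$ at least twice along $\Sigma$. By \eqref{point} and \eqref{ab},
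\[
4\ell^2\le\Big(\int_{\Sigma\cap E}\frac{|\partial_eW|}{|W|}\Big)^2
\le\Big(\frac{\mu a}\lambda+\frac b\mu\Big)\int_{\Sigma\cap E}\frac{J_W}{|W|^2}
=2\sqrt{ab/\lambda}\int_{\Sigma\cap E}\frac{J_W}{|W|^2}.
\]
We enlarge $\Sigma$ in the last integral to the whole line, and integrate over all such lines. As $U_s$ is connected, they fill a strip of width $\osc_{U_s}(p\cdot e^\perp)$. Now \eqref{laest} follows from \eqref{area}.
\end{proof}

\begin{rem}
The second inequality in \eqref{cs} is the point where the variational structure is essential. It fails if $D^2F$ is replaced by the non-symmetric differential of a general monotone field.
\end{rem}

We return to the map $w$ of Lemma \ref{wlemma}, and write $d(t)=\diam U_t$.

\begin{prop}\label{decay}
Let $F\in\cF_M$. Then
\begin{equation}\label{dlog}
d(t)\le C\log^{-2}(2/t),\qquad 0<t\le1 .
\end{equation}
Assume in addition that $|P_0|\le1$ and that, for some $\kappa\le M$,
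\begin{equation}\label{upper}
D^2F\le\kappa I\ \text{ in }\D_2,\qquad D^2F\le MI\ \text{ in }\C.
\end{equation}
Then
\begin{equation}\label{dhol}
d(t)\le C\,t^{\alpha_\kappa},\qquad 0<t\le1 .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1. The logarithmic estimate.} By Lemma \ref{wlemma} (2) there is $b=b(M)$ which bounds the diameters of both $U_1$ and $\nabla F(U_1)$. Let $t_n=\exp(-27(2^n-1))$. We show by induction that $d(t_n)\le4^{-n}b$. This holds for $n=0$.

Assuming it for $n$, apply Lemma \ref{la} with $t=t_n$, $s=t_{n+1}$, $\lambda=1$ and $a=4^{-n}b$, choosing $e^\perp$ parallel to a diameter of $\overline{U_s}$. Then $\mu=2^n$ and $\log(t/s)-\log\mu\ge26\cdot2^n$. Therefore
\[
d(t_{n+1})\le\frac{2\pi\,2^{-n}b}{26\cdot 2^n}\le 4^{-n-1}b .
\]
Since $\log(2/t)\le54\cdot2^n$ for $t_{n+1}<t\le t_n$, we obtain \eqref{dlog}.

\smallskip

\emph{Step 2. Four widths.} Now assume \eqref{upper} and $|P_0|\le1$. By \eqref{dlog} there is $t_*=t_*(M)\in(0,1)$ with $U_{t_*}\subset\D_2$. For $j=1,2$ define
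\[
a_j(t)=\osc_{U_t}p_j,\qquad b_j(t)=\osc_{U_t}F_j .
\]
Let $t\le t_*$ and $s=t\exp(-20\kappa^{1/4})$. As $\log\kappa\le\frac4e\kappa^{1/4}$, we have
\begin{equation}\label{ellbig}
\ell:=\log\frac ts-\log\kappa\ge\Big(20-\frac4e\Big)\kappa^{1/4}\ge 2\pi e\,\kappa^{1/4},
\end{equation}
where $e$ is Euler's number.

Apply Lemma \ref{la} to horizontal segments, with $\lambda=1$ and with the smallest $a$ and $b$ allowed in \eqref{ab}. Then $a\le a_1(t)$ and $b\le b_1(t)$. Moreover $a\le b\le\kappa a$, and so $|\log\mu|\le\log\kappa$. Arguing in the same way with vertical segments, we get
\begin{equation}\label{primal}
\ell\,a_2(s)\le2\pi\sqrt{a_1(t)b_1(t)},\qquad
\ell\,a_1(s)\le2\pi\sqrt{a_2(t)b_2(t)} .
\end{equation}

\smallskip

\emph{Step 3. Duality.} The map $\nabla F$ is a diffeomorphism of $\C$ with inverse $\nabla F^*$. Let
\[
\tilde w=-i\,w\circ\nabla F^*=\tilde h+i\tilde h^*,\qquad
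\tilde h=h^*\circ\nabla F^*,\quad \tilde h^*=-h\circ\nabla F^* .
\]
By \eqref{conj} and the chain rule, at corresponding points,
\[
\nabla\tilde h=(\nabla h)^\perp,\qquad
\nabla\tilde h^*=-(D^2F)^{-1}\nabla h=D^2F^*\,(\nabla\tilde h)^\perp .
\]
Thus Lemma \ref{la} applies to $F^*$ and $\tilde w$. The set $\{|\tilde w|<t\}$ is $\nabla F(U_t)$, and there $\kappa^{-1}I\le D^2F^*\le I$. The roles of $a_j$ and $b_j$ are now exchanged. With $\lambda=1/\kappa$ and the smallest admissible $a$ and $b$, we have $1/\kappa\le\mu\le1$. Consequently
\begin{equation}\label{dual}
\ell\,b_2(s)\le2\pi\sqrt{\kappa\,a_1(t)b_1(t)},\qquad
\ell\,b_1(s)\le2\pi\sqrt{\kappa\,a_2(t)b_2(t)} .
\end{equation}

\smallskip

\emph{Step 4. The product.} Let $\Pi=a_1a_2b_1b_2$. Multiplying the four inequalities in \eqref{primal} and \eqref{dual}, and using \eqref{ellbig}, we find that
\[
\Pi(s)\le\frac{(2\pi)^4\kappa}{\ell^4}\,\Pi(t)\le e^{-4}\,\Pi(t)=\Big(\frac st\Big)^{4\alpha_\kappa}\Pi(t).
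\]
Since $\Pi$ is nondecreasing and $\Pi(1)\le C$, iteration gives $\Pi(t)\le Ct^{4\alpha_\kappa}$ for $t\le1$.

Finally, by \eqref{upper}, Lemma \ref{wlemma} (3) and (Q2), the set $U_t$ contains a disc of radius $d(t)/C$. Because $F_{jj}\ge1$, all four widths are at least $d(t)/C$. Hence $d(t)^4\le C\,\Pi(t)$, and \eqref{dhol} follows.
\end{proof}

We can now prove the a priori form of Theorems \ref{main} and \ref{onesided}.

\begin{thm}\label{apriori}
Let $F\in\cF_M$, and let $u$ be a smooth solution of \eqref{EL} near $\overline\D$ with $|\nabla u|\le M$. Then for $z_0,z_1\in\D_{1/2}$,
\[
|\nabla u(z_1)-\nabla u(z_0)|\le C\log^{-2}\big(2/|z_1-z_0|\big).
\]
If also $|\nabla u|\le1$ and \eqref{upper} holds, then
\[
|\nabla u(z_1)-\nabla u(z_0)|\le C\,|z_1-z_0|^{\alpha_\kappa}.
\]
\end{thm}

\begin{proof}
Let $z_0\ne z_1$ and $P_j=\nabla u(z_j)$. Choose $c$ by Proposition \ref{compare}, and form $w$ with this $c$ and with the base point $P_0$. By Lemma \ref{wlemma} (1), we have $|w(P_1)|<t$ for $t=C|z_1-z_0|$. Thus $P_0$ and $P_1$ both lie in $U_t$. If $t\le1$, the claims follow from Proposition \ref{decay}. If $t>1$, they follow from $|P_1-P_0|\le2M$.
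\end{proof}

The estimates \eqref{mainest} and \eqref{logest} are deduced from Theorem \ref{apriori} in the appendix.

\section{Piecewise quadratic integrands}

In this section we prove the upper bound in \eqref{twosided} and Theorem \ref{sharp}. For $S\ge1$ define $\psi\in[\frac\pi8,\frac\pi2)$ and $\gamma_S$ by
\begin{equation}\label{gammaS}
\tan\psi=S\tan\frac\pi8,\qquad \gamma_S=\frac1{2\psi}\arctan\frac{2S}{S^2+1}.
\end{equation}
Clearly $0<\gamma_S\le1$. If $S\ge2$, then $2\psi>\pi/3>1$. Hence in all cases
\begin{equation}\label{gammabound}
\gamma_S\le 2/S .
\end{equation}

\begin{prop}\label{example}
For each $S\ge1$ there is an integrand $F_S\in C^{1,1}$, positively homogeneous of degree two, with
\begin{equation}\label{FS}
I\le D^2F_S\le S^4I,\qquad |\nabla F_S(p)|\le2S^2|p|,
\end{equation}
for which \eqref{EL} has a nonzero solution $u_S\in C^1(\C)$ that is positively homogeneous of degree $1+\gamma_S$.
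\end{prop}

\begin{proof}
Write $\gamma=\gamma_S$ and $T=\tan(\gamma\psi)<1$. Define $\omega_1,\omega_2\in(0,\frac\pi2)$ by
\[
\tan\omega_1=T/S,\qquad \tan\omega_2=ST .
\]
By \eqref{gammaS}, $T(S+1/S)=1-T^2$, which means that
\begin{equation}\label{angles}
\omega_1+\omega_2=\pi/4 .
\end{equation}
Let
\[
\varrho=\frac{\cos^2\omega_1}{\cos^2\omega_2}=S^2\,\frac{1+S^2T^2}{S^2+T^2}.
\]
The first expression shows that $1\le\varrho\le2$, and the second that $\varrho\le S^2$.

\smallskip

\emph{The integrand.} Put $q_1=(p_1+p_2)/\sqrt2$ and $q_2=(p_1-p_2)/\sqrt2$, and set
\[
F_S(p)=
\begin{cases}
\frac12S^2\,(S^2p_1^2+p_2^2), & |\arg p-\frac\pi2|\le\omega_1,\\[3pt]
\frac12\varrho\,(S^2q_1^2+q_2^2), & |\arg p-\frac\pi4|\le\omega_2 .
\end{cases}
\]
By \eqref{angles}, this extends to the plane as a function invariant under the symmetries of the square. Consider the unit vector on the common ray $\arg p=\frac\pi2-\omega_1=\frac\pi4+\omega_2$, and recall that $\tan\omega_2=S^2\tan\omega_1$. The gradient of the first form there has argument $\frac\pi2-\omega_2$ and length $S^2\cos\omega_1/\cos\omega_2$. The gradient of the second has argument $\frac\pi4+\omega_1$ and length $\varrho S^2\cos\omega_2/\cos\omega_1$. These agree, and by Euler's identity so do the values of the two forms. Thus $F_S$ is $C^1$ and piecewise quadratic.

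The eigenvalues of its Hessian are $S^4$, $S^2$, $\varrho S^2$ and $\varrho$, which gives the first bound in \eqref{FS}. The second is clear in the sectors about the diagonals. In the sector about the $p_2$-axis it follows from $S^2|p_1|\le|p_2|\tan\omega_2\le|p_2|$.

\smallskip

\emph{The solution.} Write $z=x+iy$, $X=(x+y)/\sqrt2$ and $Y=(x-y)/\sqrt2$. With a constant $k>0$ to be chosen, let
\[
u_S(z)=
\begin{cases}
\Im\,(x+iSy)^{1+\gamma}, & 0\le\arg z\le\frac\pi8,\\[3pt]
k\,\Re\,(X+iSY)^{1+\gamma}, & \frac\pi8\le\arg z\le\frac\pi4 .
\end{cases}
\]
In the first sector $\vartheta=\arg(x+iSy)$ runs over $[0,\psi]$, and $\nabla u_S$ is a positive multiple of $(\sin\gamma\vartheta,\,S\cos\gamma\vartheta)$. Hence $\arg\nabla u_S$ runs from $\frac\pi2$ to $\frac\pi2-\omega_1$. In the second sector $\vartheta=\arg(X+iSY)$ also runs over $[0,\psi]$, and $(\partial_Xu_S,\partial_Yu_S)$ is a positive multiple of $(\cos\gamma\vartheta,\,-S\sin\gamma\vartheta)$. Hence $\arg\nabla u_S$ runs from $\frac\pi4$ on the diagonal to $\frac\pi4+\omega_2$ on the ray $\arg z=\frac\pi8$.

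By \eqref{angles}, the two gradients have the same direction on this ray, and we choose $k$ to make them equal. The values then agree by Euler's identity. Extend $u_S$ evenly across the diagonals and oddly across the axes. This gives a function in $C^1(\C)$.

In the two sectors we have $S^2\partial_x^2u_S+\partial_y^2u_S=0$ and $S^2\partial_X^2u_S+\partial_Y^2u_S=0$, respectively. In view of the ranges of $\nabla u_S$ found above, both equations are \eqref{EL}. By symmetry, the continuous field $\nabla F_S(\nabla u_S)$ is smooth and divergence free off finitely many rays. It is therefore divergence free in $\C$ in the sense of distributions.
\end{proof}

Any multiple of $u_S$ is again a solution, and we normalize so that $\max_{\partial\D}|\nabla u_S|=1$. Then
\begin{equation}\label{growth}
\nabla u_S(0)=0,\qquad \max_{|z|=r}|\nabla u_S(z)|=r^{\gamma_S}.
\end{equation}
Taking $S=\kappa^{1/4}$ and recalling \eqref{gammabound}, we obtain the upper bound in \eqref{twosided}.

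\begin{rem}\label{asymp}
The exact ellipticity ratio of $F_S$ is $S^4/\varrho$. As $S\to\infty$ we have $\varrho\to2$ and $S\gamma_S\to2/\pi$. Hence $\limsup_{\kappa\to\infty}\kappa^{1/4}\beta(\kappa)\le2^{3/4}/\pi$. Also, by the approximation in the appendix, \eqref{mainest} fails for exponents greater than $2\kappa^{-1/4}$ even if only smooth integrands are allowed.
\end{rem}

\begin{proof}[Proof of Theorem \ref{sharp}]
The function $G_S=F_S-\frac12|p|^2$ is convex. For $\delta>0$, let $G_{S,\delta}$ be the supremum of its tangent planes at the points of $\D_\delta$. This convex function equals $G_S$ in $\D_\delta$, and by \eqref{FS} it is $3S^2\delta$-Lipschitz in $\C$.

Given $r$, take $S=\log(1/r)$, $\delta=2S^{-2}$ and
\[
F=\tfrac12|p|^2+G_{S,\delta},\qquad u=S^{-2}u_S .
\]
Then $F$ is $10$-Lipschitz on $\D_4$, and $F=F_S$ near $\nabla u(\overline\D)$. So $u$ solves \eqref{EL} in $\D$, and by convexity it is a minimizer. By \eqref{growth} and \eqref{gammabound},
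\[
\max_{|z|=r}|\nabla u(z)-\nabla u(0)|=S^{-2}e^{-S\gamma_S}\ge e^{-2}S^{-2}.
\]
This proves the first claim.

For the second, let $\xi_j=2^{-j}\in\C$, $j\ge1$, and choose $\delta_j$ so small that $G_{j,\delta_j}$ is $2^{-j-2}$-Lipschitz. The functions
\[
V_j(p)=|p|^2-|p-\xi_j|^2+G_{j,\delta_j}(p-\xi_j)
\]
are convex and uniformly Lipschitz, and $V_j(\xi_j)=|\xi_j|^2$. For $n\ne j$ we have $|\xi_n-\xi_j|\ge\max\{2^{-n-1},2^{-j-1}\}$, and therefore
\[
V_n(\xi_j)\le|\xi_j|^2-\tfrac12|\xi_n-\xi_j|^2\le V_j(\xi_j)-2^{-2j-3}.
\]
It follows that $\sup_nV_n$ is a finite convex function which equals $V_j$ near $\xi_j$. Let $F=\frac12|p|^2+\sup_nV_n$. Near $\xi_j$, this integrand differs by an affine function from $F_S(p-\xi_j)$ with $S=j$. Thus $\xi_j\cdot z+\varepsilon u_j(z)$ is a minimizer in $\D$ for small $\varepsilon>0$. By \eqref{growth} and \eqref{gammabound}, it is not in $C^{1,\gamma}_{\loc}$ for $\gamma>2/j$.
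\end{proof}

\section{Schauder estimates for non-autonomous integrands}

Corollary \ref{schauder} follows from Theorem \ref{main} by freezing the coefficients, as in \cite[Section 4]{ACFJK}. The only point to note is that the frozen equation is again variational.

\begin{proof}[Proof of Corollary \ref{schauder}]
Let $B_R\Subset\Omega$ be a disc with centre $z_0$ and radius $R\le1$. Let $v$ minimize $\int_{B_R}F(z_0,\nabla v)$ with the boundary values of $u$. Testing both equations with $u-v$ gives
\[
\|\nabla u-\nabla v\|_{L^2(B_R)}\le CR^\gamma\big(R+\|\nabla u\|_{L^2(B_R)}\big).
\]
For concentric discs $B_\rho\subset B_R$, put
\[
N(\rho)=\|\nabla u\|_{L^2(B_\rho)},\qquad E(\rho)=\inf_{q\in\C}\|\nabla u-q\|_{L^2(B_\rho)} .
\]
Theorem \ref{main} applies to $v$. It also applies to $v-q\cdot z$, with the integrand $F(z_0,q+\cdot)$. Together with the comparison estimate this yields
\begin{align*}
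N(\rho)&\le C\big(\rho/R+R^\gamma\big)N(R)+CR^{1+\gamma},\\
E(\rho)&\le C(\rho/R)^{1+\alpha_\kappa}E(R)+CR^\gamma\big(R+N(R)\big).
\end{align*}
We use the iteration lemma \cite[Chapter III, Lemma 2.1]{Gia}. The first inequality gives $N(\rho)\le C\rho^{1-\varepsilon}$ for every small $\varepsilon>0$, locally uniformly in $z_0$. The second then gives $E(\rho)\le C\rho^{1+\gamma-\varepsilon}$, so $\nabla u$ is locally bounded by Campanato's theorem. Hence $N(\rho)\le C\rho$. A second application gives $E(\rho)\le C\rho^{1+\gamma}$, which is the claim.
\end{proof}

\appendix

\section{Reduction to smooth integrands}

Fix a cut-off function $\chi\in C_0^\infty(\D_4)$ with $0\le\chi\le1$ and $\chi=1$ on $\D_3$. Fix also a smooth convex radial function $\theta$ with $\theta=0$ on $\D_2$ and $D^2\theta=I$ outside $\D_3$. If $D^2F\ge I$ in the sense of distributions and $F(0)=0$, define
\begin{equation}\label{trunc}
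\tilde F=\chi F+\Gamma\theta,\qquad \Gamma=1+C_0\|\nabla F\|_{L^\infty(\D_4)} .
\end{equation}
For a large absolute constant $C_0$ we have $D^2\tilde F\ge I$, since $\chi D^2F\ge0$ and the other terms of $D^2(\chi F)$ involve only $F$ and $\nabla F$. Moreover $\tilde F=F$ in $\D_2$, and $D^2\tilde F=\Gamma I$ outside $\D_4$.

\begin{proof}[Proof of Theorem \ref{main}]
It remains to prove \eqref{mainest}. We may assume that $\lambda=1$. Standard mollifications $F_n$ of $F$ satisfy \eqref{ell}, and $\nabla F_n\to\nabla F$ uniformly. The minimizers $u_n$ for $F_n$ with the boundary values of $u$ are smooth in $\D$. By uniform convexity they converge to $u$ in $W^{1,2}(\D)$. So we may assume that $F$ and $u$ are smooth.

The derivatives of $u$ solve a uniformly elliptic linear equation, and hence
\[
m_0:=\sup_{\D_{3/4}}|\nabla u|\le C(\kappa)\|\nabla u\|_{L^2(\D)} .
\]
We may assume that $m_0>0$. Replace $u$ by $u/m_0$ and $F$ by $F(m_0\,\cdot)/m_0^2$, and subtract from $F$ its tangent plane at the origin. Now $|\nabla u|\le1$ in $\D_{3/4}$, and there $u$ solves the equation for the integrand $\tilde F$ of \eqref{trunc}. This integrand belongs to $\cF_M$ and satisfies \eqref{upper} with $M=M(\kappa)$. Applying Theorem \ref{apriori}, after rescaling, in the discs of radius $1/4$ centred in $\D_{1/2}$ gives \eqref{mainest}.
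\end{proof}

\begin{proof}[Proof of Theorem \ref{onesided}]
Normalize $F(0)=0$ and define $\tilde F$ by \eqref{trunc}. For a compactly supported Lipschitz function $\varphi$, the convex function $\tau\mapsto\int_\D\tilde F(\nabla u+\tau\nabla\varphi)$ has a local minimum at $\tau=0$, because $\tilde F=F$ in $\D_2$. By convexity and density, $u$ minimizes the integral for $\tilde F$ in $u+W^{1,2}_0(\D)$.

Let $F_n$ be the mollification of $\tilde F$ with a radial kernel supported in $\D_{1/n}$. Then $F_n\to\tilde F$ uniformly in $\C$, and $D^2F_n=\Gamma I$ outside $\D_5$. Also $F_n\in\cF_M$ with $M=M(L)$. The minimizers $u_n$ for $F_n$ in $u+W^{1,2}_0(\D)$ are smooth in $\D$, and
\[
\tfrac12\|\nabla u_n-\nabla u\|_{L^2(\D)}^2\le\int_\D\big(\tilde F(\nabla u_n)-\tilde F(\nabla u)\big)\le2\pi\|F_n-\tilde F\|_\infty\to0 .
\]

Each $u_n$ is harmonic where $|\nabla u_n|>5$. Therefore $(\partial_eu_n-5)_+$ is subharmonic for every unit vector $e$. By the mean value inequality, $|\nabla u_n|$ is bounded in $\D_{3/4}$ by an absolute constant for all large $n$. We enlarge $M$ if necessary, and apply Theorem \ref{apriori} in the discs of radius $1/4$ centred in $\D_{1/2}$. This gives \eqref{logest} for $u_n$, with a constant depending only on $L$. Letting $n\to\infty$ completes the proof.
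\end{proof}

\begin{thebibliography}{99}

\bibitem{ACFJK17}
K.~Astala, A.~Clop, D.~Faraco, J.~J\"a\"askel\"ainen, and A.~Koski.
\newblock Nonlinear Beltrami operators, Schauder estimates and bounds for the Jacobian.
\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 34 (2017), 1543--1559.

\bibitem{ACFJK}
K.~Astala, A.~Clop, D.~Faraco, J.~J\"a\"askel\"ainen, and A.~Koski.
\newblock Improved H\"older regularity for strongly elliptic PDEs.
\newblock {\em J. Math. Pures Appl.} 140 (2020), 230--258.

\bibitem{AIM}
K.~Astala, T.~Iwaniec, and G.~Martin.
\newblock {\em Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}.
\newblock Princeton University Press, Princeton, NJ, 2009.

\bibitem{BK}
A.~Baernstein II and L.~V. Kovalev.
\newblock On H\"older regularity for elliptic equations of non-divergence type in the plane.
\newblock {\em Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} 4 (2005), 295--317.

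\bibitem{DS}
D.~De Silva and O.~Savin.
\newblock Minimizers of convex functionals arising in random surfaces.
\newblock {\em Duke Math. J.} 151 (2010), 487--532.

\bibitem{Gia}
M.~Giaquinta.
\newblock {\em Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}.
\newblock Princeton University Press, Princeton, NJ, 1983.

\bibitem{Guerra}
A.~Guerra.
\newblock On the sharp H\"older exponent in the De Giorgi--Nash--Moser theory.
\newblock arXiv:2606.28244.

\bibitem{HW}
P.~Hartman and A.~Wintner.
\newblock On the local behavior of solutions of non-parabolic partial differential equations.
\newblock {\em Amer. J. Math.} 75 (1953), 449--476.

\bibitem{HouZhu}
Z.~Hou and J.-F. Zhu.
\newblock Improved H\"older regularity for elliptic equations of non-divergence type in the plane.
\newblock arXiv:2604.11536.

\bibitem{HuangZhu}
J.~Huang and J.-F. Zhu.
\newblock Sharp H\"older regularity for autonomous Beltrami equations.
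\newblock arXiv:2610.25702.

\bibitem{IM}
T.~Iwaniec and J.~J. Manfredi.
\newblock Regularity of $p$-harmonic functions on the plane.
\newblock {\em Rev. Mat. Iberoamericana} 5 (1989), 1--19.

\bibitem{Katgi}
Katgi.
\newblock Sharp gradient regularity for planar orthotropic $p$-harmonic functions.
\newblock arXiv:2612.15237.

\bibitem{LL}
T.~Lacombe and X.~Lamy.
\newblock On $C^1$ regularity for degenerate elliptic equations in the plane.
\newblock arXiv:2407.00775.

\bibitem{Mooney}
C.~Mooney.
\newblock Hilbert's 19th problem revisited.
\newblock arXiv:2106.02507.

\bibitem{Morrey}
C.~B. Morrey, Jr.
\newblock On the solutions of quasi-linear elliptic partial differential equations.
\newblock {\em Trans. Amer. Math. Soc.} 43 (1938), 126--166.

\bibitem{PS}
L.~C. Piccinini and S.~Spagnolo.
\newblock On the H\"older continuity of solutions of second order elliptic equations in two variables.
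\newblock {\em Ann. Scuola Norm. Sup. Pisa (3)} 26 (1972), 391--402.

\end{thebibliography}

\end{document}
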